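# Fluctuations of a one-dimensional infection front started from a general initial condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Red and blue particles perform independent simple random walks on $\mathbb Z$ with jump rates $D_R$ and $D_B$, and a blue particle becomes red when it meets a red one. Bérard and Ramírez proved that, for $D_R=D_B$ and Poisson initial data, the rightmost red particle has Brownian fluctuations. They left other initial conditions open. We settle this question for all $D_R,D_B>0$. For i.i.d. initial particle numbers with mean $\rho$, variance $\chi$ and finite moments, the speed $v(\rho)$ depends only on $\rho$. The centered front converges to $\sigma B_t+\kappa\sqrt t$, where $\sigma^2$ is affine in $\chi$ and $\kappa$ is an explicit multiple of $(\rho-\chi)(1/v)''(\rho)$. The Brownian limit therefore fails in general for non-Poisson data. The result follows from an invariance principle for deterministic initial configurations. We also show that $v(\rho)=\rho D_R/2$ when $D_B=0$.

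## 1. Introduction

Put $\xi(x)$ particles at each site $x\in\mathbb Z$, and color them red if $x\le0$ and blue if $x>0$. The particles perform independent continuous-time simple random walks, with total jump rate $D_R$ when red and $D_B$ when blue. A blue particle turns red as soon as it shares a site with a red one. The *front* $r_t$ is the position of the rightmost red particle at time $t$.

Physicists use this system as a stochastic counterpart of the Fisher–KPP equation [12, 13]. The mathematical literature contains the following results.

- For $D_B=0$, the frog model, Comets, Quastel and Ramírez [3] proved a central limit theorem for the front.
- For $D_R=D_B$ and Poisson data, Kesten and Sidoravicius [8, 9] proved linear growth and a shape theorem.
- In the same setting on $\mathbb Z$, Bérard and Ramírez [2] proved a functional central limit theorem. They also treated a remanent variant with $D_R\ge D_B$.
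- For arbitrary positive rates, Dauvergne and Sly [4] proved linear growth when the initial condition dominates a Poisson one.

When blue particles move, all these arguments rely on the Poisson law, and the extension to other initial conditions is raised as a problem in [2]. The blue particles become locally Poisson long before the front reaches them, so one might expect the theorem of [2] to remain true. Our first result shows that the speed is unchanged but the fluctuations are not.

**Theorem 1.** *Let $D_R,D_B>0$. There are functions $v,\sigma_0:(0,\infty)\to(0,\infty)$, with $v$ of class $C^\infty$, for which the following holds. Let $(\xi(x))$ be i.i.d. with mean $\rho>0$, variance $\chi\ge0$ and finite moments of all orders. Then $r_t/t\to v=v(\rho)$ almost surely, and, in law on the Skorohod space,*
$$
\frac{r_{nt}-vnt}{\sqrt n}\ \Longrightarrow\ \Big(\sigma_0^2+\chi\,\frac{(v')^2}{v}\Big)^{1/2}B_t+\kappa\sqrt t,
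\qquad
\kappa=\frac{(\rho-\chi)\,v^2\,\tau''}{2\sqrt{\pi D_B}} .
$$
*Here $B$ is a standard Brownian motion, $\tau=1/v$, and all functions are evaluated at $\rho$.*

For Poisson data $\chi=\rho$, so $\kappa=0$. The case $\chi=0$ includes the configuration with one particle per site.

Theorem 1 comes from a statement about a fixed configuration. We say that $\xi$ satisfies **(H)** if, for every $\delta>0$, there is $C_\delta$ such that
$$
\Big|\sum_{x\in I}(\xi(x)-\rho)\Big|\le C_\delta N^{\delta}|I|^{1/2}\qquad\text{for all $N\ge1$ and all intervals }I\subset[-N,N].
$$
Let $p_t$ be the transition kernel of a blue walk and $T_n$ the time at which the front reaches $n$. Define
$$
q_x=\Big(\sum_yp_{x\tau}(x-y)\xi(y)-\rho\Big)^2-\sum_yp_{x\tau}(x-y)^2\xi(y),
$$
$$
\Theta_n=n\tau+\tau'\sum_{x=1}^n(\xi(x)-\rho)+\frac{\tau''}2\sum_{x=1}^nq_x .
$$

**Theorem 2.** *Let $D_R,D_B>0$, and let $\xi$ be a deterministic configuration satisfying* (H). *Then $r_t/t\to v(\rho)$ almost surely, and*
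$$
n^{-1/2}\big(T_{\lfloor nu\rfloor}-\Theta_{\lfloor nu\rfloor}\big)\ \Longrightarrow\ \tau^{3/2}\sigma_0B_u .
$$

The last result shows that the term $\kappa\sqrt t$ does occur.

**Theorem 3.**

(a) *For all $D_R,D_B>0$, the open set $\{\rho:\tau''(\rho)>0\}$ accumulates at $0$.*

(b) *Let $D_B=0$, and start from Poisson data with one extra red particle at the origin. Then $(T_x-T_{x-1})_{x\ge1}$ is stationary with mean $2/(\rho D_R)$, and $T_n/n$ converges to this value almost surely.*

(c) *As $D_B\to0$, the function $v$ converges to $\rho D_R/2$ in $C^2_{\rm loc}$. In particular, for every $\rho$ and every $\chi\ne\rho$,*
$$
\kappa\sim\frac{D_R(\rho-\chi)}{2\rho\sqrt{\pi D_B}} .
$$

Here is the origin of $\kappa$. When the front reaches $x$, the blue particles ahead of it differ from a Poisson field by a pair correlation of order $(\chi-\rho)x^{-1/2}$. This changes the mean time needed to cross one site by $\tau''/2$ times that amount. Summed over $n$ sites, the change has order $\sqrt n$, the same as the fluctuations. When $\tau''>0$, more regular initial data give a more advanced front, in line with the comparison of Johnson and Junge [7] for frogs.

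The proof must therefore describe the local behavior of the front with an error $o(x^{-1/2})$, without monotonicity and without Poisson invariance. We first show that the Poisson model forgets any reasonable past at a superpolynomial rate. We then condition the non-Poisson process on the history of its red particles, and expand the law of the blue particles to second order around a Poisson law. The first-order term is eliminated by conservation of the number of particles. The second-order term is a martingale whose mean can be computed.

Several ingredients come from earlier work. The description of blue particles as a Poisson field avoiding the past front appears in [2, 15, 4]. Separating the front from old particles by a space–time curve is the idea behind the renewal structures of [3, 2]. Our expansion uses the convolution algebra of Le Cam [11], and plays the role of the second-order Boltzmann–Gibbs principle of Gonçalves and Jara [6]. A splitting of the variance into initial and dynamical parts is known for the current of independent walks [14].

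We do not determine the sign of $\tau''$ for all parameters. Our argument is one-dimensional and gives no information on the shape theorem for unequal rates in higher dimensions.

Section 2 sets up the process, and Section 3 proves ballisticity estimates. Section 4 treats the Poisson model. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6.

## 2. Formal construction of the process

By a change of time unit, we assume $D_R,D_B\le1$.

### 2.1. The front as a barrier

Each particle $i$ has an initial position $x_i$ and a *free path* $X^i$, which is a walk of rate $D_B$ started at $x_i$. A second, independent walk of rate $D_R$ gives its increments after infection.

Jumps are to nearest neighbors and never simultaneous, so all blue particles lie strictly to the right of the front. Define the *barrier* by $\varphi_t=r_t$ for $t>0$, $\varphi_0=0$, and $\varphi_t=-\infty$ for $t<0$. Particle $i$ is blue at time $t$ exactly when $X^i_s>\varphi_s$ for all $s\in[0,t]$.

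Set $R_t=\sup_{s\le t}\varphi_s$, $T_0=0$ and $\Delta_x=T_x-T_{x-1}$. Let $\nu_x$ be the number of particles infected during $(T_{x-1},T_x]$. The process is well defined up to each $T_x$, and the estimates below show that $T_x\to\infty$. Let $\mathcal G_x$ be generated by the trajectories, up to time $T_x$, of the particles that are red at that time.

### 2.2. The Poisson model with a prescribed history

A *history* is a pair $h=(\varphi,\mathbf y)$. Here $\varphi:(-\infty,0]\to[-\infty,0]$ is a past barrier with $\varphi_0=0$, and $\mathbf y$ is a configuration of red particles in $(-\infty,0]$. We write $h_x$ for the history at time $T_x$, translated so that $(x,T_x)$ becomes the origin.

Let $\Pi$ be the Poisson process of two-sided blue paths forming the stationary system of density $\rho$. Under $\mathbb P^\rho_h$, the red particles start from $\mathbf y$, and the blue particles are the paths of $\Pi$ that stay above $\varphi$ on $(-\infty,0]$. At time $0$ they form a Poisson field of intensity $\rho\,u(z)$, where $u(z)$ is the probability that a walk run backward from $z$ stays above $\varphi$.

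Deleting the particles that are still blue at time $T_x$ does not affect the red particles up to $T_x$. Neither does adding paths that stay above the barrier until $T_x$. The Mecke formula [10] thus gives the Markov property: given $\mathcal G_x$, the translated process has law $\mathbb P^\rho_{h_x}$.

### 2.3. Deterministic initial conditions

Let $\xi$ be deterministic and $D_B>0$, and include the labels of the red particles in $\mathcal G_x$. For the same reason as above, given $\mathcal G_x$ the blue particles are independent walks conditioned to have stayed above the barrier.

For $x_i>0$, let $S_i(x)>0$ be the probability that an independent blue walk from $x_i$ stays above the observed barrier on $[0,T_x]$. Put
$$Z_i(x)=\mathbf 1\{i\text{ is blue at }T_x\}/S_i(x).$$
While $i$ and $j$ are blue, the red particles evolve as in the system without them. Hence, for $i\ne j$ and any nonnegative function $Y$ of the data generating $\mathcal G_x$,
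$$
\mathbb E[Z_i(x)Y]=\mathbb E^{-i}[Y],\qquad \mathbb E[Z_i(x)Z_j(x)Y]=\mathbb E^{-i,-j}[Y], \tag{1}
$$
where the superscripts list the deleted particles. In particular, $Z_i$ and $Z_iZ_j$ are $(\mathcal G_x)$-martingales.

### 2.4. A family of curves

For large $a$, define
$$\Gamma_a(s)=\min\{(s/a-a)_+,\,s^{2/3}\}.$$
This function is $1/a$-Lipschitz, vanishes on $[0,a^2]$, and equals $s^{2/3}$ for $s\ge2a^3$. Moreover, $0\le\Gamma_{a/2}-\Gamma_a\le2a^2$.

If $W$ is a walk of rate at most $1$ started at $0$, then $e^{W_s/a-s/a^2}$ is a supermartingale. This, together with Bernstein's inequality on dyadic time intervals, gives for $y\ge0$ and $s_0\ge2a^3$
$$
P\big(\exists s:\ W_s\ge y+\Gamma_a(s)\big)\le e^{1-y/a}+Ce^{-c\sqrt{y+a^2}}, \tag{2}
$$
$$
P\big(\exists s\ge s_0:\ W_s\ge\Gamma_a(s)\big)\le Ce^{-cs_0^{1/3}}. \tag{3}
$$

## 3. Ballisticity estimates

### 3.1. Good histories

Fix a compact interval $J\subset(0,\infty)$. All estimates for the Poisson model are uniform in $\rho\in J$ and $D_B\in[0,1]$. Scales $a$ are large powers of two, and $b=Ma$ for an integer constant $M$ chosen below. A history is *$a$-good* if:

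- (G1) $\varphi_{-s}\le-\Gamma_a(s)$ for all $s\ge0$;
- (G2) there are at least $a$ red particles in $[-2b,0]$;
- (G3) $\sum_{y\in\mathbf y}e^{y/a}\le e^a$.

A particle is *calm at time $t$* if it satisfies three conditions. Its free path obeys $X_{t-s}>X_t-b/6-\Gamma_a(s)$ for all $s\ge0$. This path moves by less than $b/6$ during $[t,t+a^2]$. Its red walk moves by less than $b/6$ in time $a^2$. By (2), we can fix $M\ge48/\min J$ so large that a particle is calm with probability at least $1/2$.

### 3.2. Short steps and long steps

**Lemma 1 (short step).** *Let $h$ satisfy* (G1) *and* (G2), *and let $z\in[b,2b]$ be an integer. With $\mathbb P^\rho_h$-probability at least $1-e^{-ca}$:*

- *$T_z\le a^2/4$, and $r_t\ge-3b$ on $[0,T_z]$;*
- *$h_z$ satisfies* (G1) *and has at least $a$ red particles in $[-b,0]$.*

*If $h$ satisfies* (G1) *and $\mathbf y$ is a single particle at $0$, then with probability at least $c$ these conclusions hold and $h_z$ is $a$-good.*

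*Proof.* A red particle in $[-2b,0]$ has probability at least $c$ of reaching $z$ within time $a^2/4$ while staying above $-3b$. Under (G2), one of them does so with probability at least $1-e^{-ca}$.

Consider the paths of $\Pi$ that are calm at time $0$ and located in $[z-2b/3,z-b/3]$. By (G1), they are blue at time $0$. Their number is Poisson with mean at least $4a$, so it is at least $a$ with probability $1-e^{-ca}$. At time $T_z\le a^2/4$ these particles lie in $(z-b,z)$, so they are red. Property (G1) for $h_z$ follows from the Lipschitz bound on $\Gamma_a$, since $T_z/a\le z$.

In the case of a single particle, the first event has probability at least $2c$. The number of blue paths that visit $(-\infty,z]$ by time $a^2$ is Poisson with mean $O(a)$, which gives (G3). ∎

**Lemma 2 (long step).** *Let $h$ be $a$-good and $x\in[a^3,2a^3]$. Divide $[0,x]$ into short steps. With probability at least $1-e^{-ca}$:*

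- *all the short steps satisfy the conclusions of Lemma 1;*
- *at most $a^4$ particles are infected by time $T_x$, and $1/(4a)\le T_x\le ax/4$;*
- *$h_x$ is both $a$-good and $a/2$-good.*

*Proof.* Lemma 1 and the Markov property give the first assertion, and hence $T_x\le ax/4$. The number of blue paths that visit $(-\infty,x]$ by this time is Poisson with mean $O(a^3)$. So it is at most $a^4$ with the required probability.

Call a particle old if it is red at time $0$. By (G3) and Doob's inequality, the positions $Y_t$ of the old particles satisfy
$$\sup_t\sum e^{Y_t/a-t/a^2}\le e^{2a}$$
with probability at least $1-e^{-a}$. They then stay below $x/2$ until $T_x$, and contribute at most $1$ to the sum in (G3) for $h_x$. This sum is thus at most $a^4+1$, at both scales.

Once $R_t\ge x/2$, only the newly infected particles can increase $R_t$, which they do at rate at most $a^4$. This gives $T_x\ge1/(4a)$ with probability $1-e^{-ca}$.

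Property (G2) at both scales follows from Lemma 1. It remains to prove (G1) at scale $a/2$, which implies it at scale $a$. Let $\varphi'$ be the barrier of $h_x$. For $s\le T_x$,
$$\varphi'_{-s}\le-b\lfloor4s/a^2\rfloor\le-\Gamma_{a/2}(s).$$
For $s>T_x$, we have $\varphi'_{-s}\le-x-\Gamma_a(s-T_x)$, while
$$\Gamma_{a/2}(s)\le\Gamma_a(s-T_x)+T_x/a+2a^2\le\Gamma_a(s-T_x)+x.\qquad∎$$

**Corollary 1.** *Let $h$ be $a$-good and $x\ge a^3$. Outside an event of probability $xe^{-ca}$:*

(i) *$r_t\ge R_s+(t-s)/a-a^2$ for $0\le s\le t\le T_x$;*

(ii) *$\Delta_y,\nu_y\le a^4$ for all $y\le x$, and $xa^{-5}\le T_x\le ax$;*

(iii) *$h_x$ is $a$-good.*

*If $x\ge3a^3$ and $a'\le a$ is large, then $h_x$ is $a'$-good outside an event of probability $xe^{-ca}+Ce^{-ca'}$.*

*Proof.* Concatenate long steps. For (i), each short step advances the record by at least $b$ in time at most $a^2/4$, and meanwhile the front stays within $5b$ of the record. For the last assertion, finish with one long step at each of the scales $a,a/2,\dots,2a'$. ∎

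### 3.3. Deterministic initial conditions

**Lemma 3.** *Let $\xi$ satisfy* (H) *with $\rho\in J$, and let $n^{\delta}\le a\le n^{1/4}$ for a fixed $\delta>0$. For large $n$, outside an event of probability $e^{-ca}$, conclusions* (i)–(iii) *hold for all $x\in[a^3,2n]$.*

*Proof.* The initial history is $a$-good by (H). The preceding proofs used only two facts about the blue particles: each short step finds $a$ calm particles, and each long step infects at most $a^4$ particles.

Fix an integer time $t\le n^2$ and an interval $I\subset[-n^2,n^2]$ of length about $b/3$. The number of particles that are calm at time $t$ and whose free path is then in $I$ is a sum of independent indicators. Its mean is
$$E\Big[\mathbf 1_{\rm calm}\sum_{y\in I}\xi(y-W_t)\Big],$$
where $W_t$ is the displacement of a free path. By (H), this mean is at least $2a$.

Similarly, the expected number of free paths that could be infected in a long step starting from a given site during $[t,t+1]$ is $O(a^3)$. Chernoff's bound and a union bound give both facts for all these times and sites simultaneously. We use them at $t=\lfloor T_y\rfloor$, where $y$ is the starting site of the step. ∎

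## 4. Loss of memory in the Poisson model

We write $m^{-\infty}$ for a quantity that is $O(m^{-k})$ for every $k$. Let $h^0$ be the history with one red particle per site on $(-\infty,0]$ and no barrier at negative times. It is $a$-good for all large $a$.

**Proposition 1.** *There is a stationary law $\mathbb Q^\rho$ for sequences $(\Delta_j,\nu_j)_{j\ge1}$ with the following properties.*

(a) *Let $h$ be $a$-good, with $m^{1/20}\le a\le m^{1/4}$. The law of $(\Delta_{m+j},\nu_{m+j})_{1\le j\le m^6}$ under $\mathbb P^\rho_h$ is at total variation distance $m^{-\infty}$ from the corresponding marginal of $\mathbb Q^\rho$.*

(b) *Under $\mathbb Q^\rho$, all moments are finite, and covariances at distance $j$ are $j^{-\infty}$.*

(c) *For every $\lambda\in\mathbb R$, the limit of $n^{-1}\operatorname{Var}_{\mathbb Q^\rho}\sum_{j\le n}(\Delta_j-\lambda\nu_j)$ is strictly positive.*

We use two auxiliary scales. Let $A$ be the least power of two above $\exp((\log m)^{1/20})$, and $K$ the least power of two above $\log^2A$. Put $k=K^3$ and $\pi_0=e^{-K^4}$. Then $A$ and $1/\pi_0$ are $m^{o(1)}$, and $e^{-cA}=m^{-\infty}$.

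### 4.1. Step 1: Escaping from the past

**Lemma 4.** *Let $h$ be both $A$-good and $K$-good, with a red particle at $0$, and let $\iota\in\{0,2\}$. There is an event $E$ of probability at least $4\pi_0$ such that:*

- *on $E$, we have $T_k\in[\iota,\iota+1]$, and no infection occurs up to time $T_k$;*
- *given $E$, the law of $(\Delta_j,\nu_j)_{k<j\le m^7}$ depends neither on $h$ nor on $\iota$;*
- *$E$ differs from an event $E'\in\mathcal G_{A^{10}}$ by a set of probability $m^{-\infty}$.*

*Proof.* Choose a red particle at $0$ and call it the runner. Define
$$
\psi(t)=t_+/K-k/2\quad(t\le A^4),\qquad \psi(t)=t/A+A^3\quad(t>A^4).
$$
Let $E$ be the intersection of four events.

- (E1) The first $k$ jumps of the runner go to the right, and the last of them occurs at a time $t_0\in[\iota,\iota+1]$.
- (E2) No blue path touches the curve $t\mapsto k-\Gamma_K(t_0-t)$, $t\le t_0$.
- (E3) The other initial red particles stay strictly below $k+\psi(t-t_0)$ at all times $t\ge0$.
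- (E4) The *reference process* has its front at or above $\psi(t)$, up to time $A^4$ and until it reaches $m^7-k$.

The reference process is seen from the point $(k,t_0)$. It consists of the runner and the paths of $\Pi$ that stay above the curve in (E2). By (G1), these paths also stay above the barrier of $h$, so they are blue particles of the true process.

Given $t_0$, the events (E2)–(E4) are independent. The reference process has law $\mathbb P^\rho_{h^*}$, where $h^*$ has barrier $-\Gamma_K(-\cdot)$ and a single red particle. On $E$, it has the same front and the same infections as the true process after $t_0$. This proves the first two assertions.

Let $E'$ be defined like $E$, but with the following changes. Conditions (E3) and (E4) are imposed only up to time $t_0+A^4$. Condition (E2) is imposed only on the paths infected by that time. Finally, we require $T_{A^{10}}\ge t_0+A^4$, which fails with probability $m^{-\infty}$ by Corollary 1(ii). Then $E'\in\mathcal G_{A^{10}}$.

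On $E'$, the front is at least $A^4/K$ at time $t_0+A^4$. So $E'\setminus E$ can occur only in three ways.

- A path violating (E2) is still blue at that time. By (2) and Bernstein's inequality, this has probability at most $e^{-cA}$.
- An initial red particle violates (E3) later. By (G3) at scale $A$, this has probability at most $e^{A-A^2}$.
- The true front later falls below $k+\psi(t-t_0)$ before reaching $m^7$. By Corollary 1(i) at scale $A$, this has probability $m^{-\infty}$.

This proves the third assertion.

It remains to bound $\mathbb P(E')$ from below. Event (E1) has probability at least $e^{-Ck\log k}$. By (2), the expected number of blue paths violating (E2) is $O(k)$, so (E2) has probability at least $e^{-Ck}$. By (G3) at scale $K$, condition (E3) fails before time $t_0+A^4$ with probability at most $e^{K-K^2/3}$.

For (E4), apply the last part of Lemma 1 and then Corollary 1, both at scale $K$, over $A^5$ sites. Since $A^5e^{-cK}\to0$, the reference front stays above $t/K-2K^2$ up to time $A^4$ with probability at least $c$. The product of these bounds exceeds $8\pi_0$. ∎

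### 4.2. Step 2: Contraction

Let $F_x\in[0,1]$ be a fixed function evaluated on $(\Delta_{x+j},\nu_{x+j})_{1\le j\le m^6}$. Let $[L_x,U_x]$ be the smallest closed interval containing $\mathbb E^\rho_hF_x$ for all $A$-good $h$. Put $d=3A^3+A^{10}$, and take $d\le x\le m$.

Start from an $A$-good history. By Corollary 1, $h_{3A^3}$ is both $A$-good and $K$-good with probability at least $1/2$. In that case apply Lemma 4 at the site $3A^3$. This gives an event $E$ of probability $\pi\ge\pi_0$, which is $\mathcal G_d$-measurable up to an error $m^{-\infty}$. The number $f^*=\mathbb E^\rho_h[F_x\mid E]$ does not depend on $h$.

The history $h_d$ is $A$-good with probability $1-m^{-\infty}$. Write $[L,U]=[L_{x-d},U_{x-d}]$. The Markov property at $d$ gives, up to errors $m^{-\infty}$,
$$
\pi f^*\in\pi[L,U],\qquad \mathbb E^\rho_hF_x\in\pi f^*+(1-\pi)[L,U].
$$
By the first relation, we may replace $f^*$ in the second by the nearest point $\bar f$ of $[L,U]$. Since $\pi\ge\pi_0$, the resulting interval is contained in $\pi_0\bar f+(1-\pi_0)[L,U]$. Hence
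$$U_x-L_x\le(1-\pi_0)(U_{x-d}-L_{x-d})+m^{-\infty}.$$
Iterating gives $U_x-L_x=m^{-\infty}$ for $x=\lfloor m/2\rfloor$.

### 4.3. Conclusion of the proof of Proposition 1

Let $h$ be as in (a), and let $x\in[m,2m]$. By Corollary 1, $h_{x-\lfloor m/2\rfloor}$ is $A$-good with probability $1-m^{-\infty}$. So, up to $m^{-\infty}$ in total variation, the law of the $m^6$ increments following $x$ depends neither on $h$ nor on $x$.

Taking $h=h^0$ and dyadic $m$, we see that these laws converge to a stationary limit $\mathbb Q^\rho$. This proves (a).

Corollary 1(ii) and (a) give $\mathbb Q^\rho(\Delta_1\vee\nu_1>m)=m^{-\infty}$. Apply (a) once from $h^0$, and once more after conditioning on $\mathcal G_{m+1}$. This shows that increments at distance $j>m$ are independent up to $m^{-\infty}$, for $j\le 3m$, which proves (b).

If the limit in (c) were zero, the variances of the partial sums would be bounded, by (b). Under $\mathbb P^\rho_{h^0}$, consider
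$$Y=\sum_{m<j\le2m}\big(\Delta_j\wedge m-\lambda(\nu_j\wedge m)\big).$$
Its variance would then be bounded as well.

Choose $\lfloor m/A^{10}\rfloor$ sites in $[m,2m-A^{10}]$, spaced $A^{10}$ apart. At each of them, the history is both $A$-good and $K$-good with probability at least $1/2$. Given such a history, the conditional means of $Y$ on the events $E$ with $\iota=0$ and $\iota=2$ differ by at least $1$.

The same holds, with $1/2$ in place of $1$, for the two disjoint events $E'$. So the martingale $\mathbb E[Y\mid\mathcal G_x]$ gains conditional variance at least $\pi_0/8$ over the next $A^{10}$ sites. Thus $\operatorname{Var}Y\ge c\pi_0m/A^{10}\to\infty$, a contradiction. ∎

### 4.4. Dependence on the density

Define $\tau(\rho)=\mathbb Q^\rho[\Delta_1]>0$ and $\bar\nu(\rho)=\mathbb Q^\rho[\nu_1]$.

Finite signed measures on particle configurations in $[1,m^6]$ form a commutative Banach algebra under superposition, with the total variation norm. Write $e_z$ for the point mass at the configuration with one particle at $z$. The unit $1$ is the point mass at the empty configuration. For a history $h$, put
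$$\beta=\sum_{z=1}^{m^6}u(z)(e_z-1),\qquad\|\beta\|\le2m^6 .$$
Then $e^{\rho\beta}$ is the law under $\mathbb P^\rho_h$ of the blue configuration in $[1,m^6]$.

Let $f$ be a function of $(\Delta_j,\nu_j)_{m<j\le m^5}$ that is bounded by a power of $m$. Let $F_f(\omega)$ be the expectation of $f\,\mathbf 1\{T_{m^5}\le m^6\}$ when the red particles start from $\mathbf y$ and the only blue particles are those of $\omega$.

**Proposition 2.** *For $h$ as in Proposition 1(a),*
$$\langle e^{\rho\beta},F_f\rangle=\mathbb Q^\rho[f]+m^{-\infty}.$$
*The functions $\tau$ and $\bar\nu$ are $C^\infty$. If $f=\Delta_j\wedge m$ with $m<j\le m^5$, then for every fixed $l\ge0$,*
$$\langle\beta^le^{\rho\beta},F_f\rangle=\tau^{(l)}(\rho)+m^{-\infty}.$$
*The same holds for $\nu_j\wedge m$ and $\bar\nu$.*

*Proof.* With probability $1-m^{-\infty}$, we have $T_{m^5}\le m^6$, and no blue particle starting beyond $m^6$ reaches $m^5$ by that time. Proposition 1(a) then gives the first claim.

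For $f=\Delta_j\wedge m$, the function $\phi(\rho)=\langle e^{\rho\beta},F_f\rangle$ is therefore within $m^{-\infty}$ of $\tau$ on $J$. Its derivatives $\phi^{(l)}=\langle\beta^le^{\rho\beta},F_f\rangle$ are bounded by $m(2m^6)^l$. Apply the interpolation inequality
$$\|g^{(l)}\|_\infty\le C_l\big(\|g\|_\infty+\|g\|_\infty^{1/2}\|g^{(2l)}\|_\infty^{1/2}\big)$$
to the difference of two such functions, with parameters between $m$ and $2m$. The difference is $m^{-\infty}$ in every $C^l$ norm. Summing over dyadic scales finishes the proof. The argument for $\nu$ is identical. ∎

## 5. General initial conditions

Let $D_B>0$, and let $\xi$ satisfy (H). Put $m=\lfloor n^\epsilon\rfloor$, and let $a$ be the least power of two above $m^{1/10}$.

We write $U\lesssim V$, or $U=\tilde O(V)$, if $|U|\le m^CV$ for a constant $C$ that does not depend on $\epsilon$. We take $\epsilon$ so small that every such factor $m^C$ is at most $n^{1/1000}$.

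An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $n^{-\infty}$. By Markov's inequality, its conditional probability given $\mathcal G_x$ is then w.o.p. equal to $1-n^{-\infty}$. All estimates are uniform over configurations satisfying (H) with given constants.

### 5.1. Step 1: Conservation of particles

The following hold w.o.p., for all times up to $n^2$ and all locations in $[-n^2,n^2]$.

- (F1) The number of free paths in an interval $I$ is $\rho|I|+\tilde O(|I|^{1/2})$.
- (F2) The net number of free paths that cross a given bond during $[0,t]$ is $\tilde O((1+t)^{1/4})$.
- (F3) Every free path visiting this region satisfies $|X_t-X_{t'}|\le m+\Gamma_a(t-t')$ for $t'\le t$.

For (F1) and (F2), the means are estimated by applying (H) conditionally on the displacement of a walk. The deviations are controlled by Bernstein's inequality. Property (F3) follows from (2). In each case we take a union bound over integer times and control the jumps in unit time intervals.

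By (F3) and (G1), a particle whose free path is beyond $x+m$ at time $T_x$ is blue. A particle whose free path is at or below $x$ at that time is red. With (F1), (F2) and Lemma 3, we obtain w.o.p.
$$
\sum_{y=1}^x\nu_y=\sum_{y=1}^x\xi(y)+\tilde O(x^{1/4}),\qquad 1\le x\le n. \tag{4}
$$

### 5.2. Step 2: The conditional intensity

We use standard local limit estimates. For $t\ge n^{1/20}$ and $|y|\le m^2\sqrt t$,
$$
p_t(y)\ge e^{-m^5},\qquad \nabla p_t(y)\lesssim t^{-1/2}p_t(y),\qquad |\nabla^2p_t(y)|+|\partial_tp_t(y)|\lesssim t^{-1}p_t(y). \tag{5}
$$
They follow by tilting the walk so that its mean is $y$ and applying Fourier inversion.

Fix $x\in[n^{1/10},n]$, and write $T=T_x$ and $Z_i=Z_i(x)$. Let $\mathcal A_x$ be the event that $h_x$ satisfies (G1) and $x/m\le T\le mx$. By Lemma 3, it holds w.o.p.

Let $I_x=\{i:|x_i-x|\le m\sqrt x\}$. A particle outside $I_x$ is very unlikely to be in $(x,x+\sqrt x]$ at time $T\le mx$. The conditional expected number of such particles is w.o.p. $n^{-\infty}$, so we may discard them. All sums over $i$ below run over $I_x$. Define
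$$
w_i=Z_ip_T(x-x_i),\qquad \hat\rho_t(y)=\sum_iZ_ip_t(y-x_i),
$$
$$
\delta_x=\hat\rho_T(x)-\rho,\qquad \hat q_x=\delta_x^2-\sum_iw_i^2 .
$$
Let $\mu_i(z)$ be the probability, given $\mathcal G_x$, that $i$ is blue and at $x+z$ at time $T$. Let $u$ be the survival function of the history $h_x$.

**Lemma 5.** *On $\mathcal A_x$, we have $w_i\lesssim x^{-1/2}$ and $\sum_iw_i\lesssim1$. Moreover, w.o.p., $\delta_x\lesssim x^{-1/5}$ and, for $1\le z\le m^6$,*
$$
\mu_i(z)=w_i\big(u(z)+\tilde O(x^{-1/2})\big),\qquad
\sum_i\mu_i(z)=(\rho+\delta_x)u(z)+\tilde O(x^{-3/5}).
$$

*Proof.* We work on $\mathcal A_x$. By time reversal,
$$\mu_i(z)=Z_i\,P_{x+z}\big(W_s>\varphi_{T-s}\text{ for all }s\le T,\ W_T=x_i\big).$$
Take $s_0=m^{20}$. By (3) and (G1), the walk touches the barrier after time $s_0$ with probability at most $e^{-m^6}$. The same bound holds for the probability that it moves by more than $s_0$ before time $s_0$. By (5), these errors are negligible compared with $p_T(x-x_i)$.

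For $z\ge2s_0$, the probability in the last display is thus $p_T(x+z-x_i)+O(e^{-m^6})$. Sum over $2s_0\le z\le m^{-C}\sqrt x$, a range on which the kernel varies by at most a factor $2$. This gives
$$S_i(x)\ge m^{-C}\sqrt x\,p_T(x-x_i).$$
Hence $w_i\lesssim x^{-1/2}$. Since $|I_x|\lesssim\sqrt x$, we also get $\sum_iw_i\lesssim1$.

Put $L_0=\lfloor x^{2/5}\rfloor$. For $L_0<z\le3L_0$, the quantity $\hat\rho_T(x+z)$ is, up to $n^{-\infty}$, the conditional mean number of blue particles at $x+z$. By (F3), all free paths in this range are blue. By (F1), the averages of $\hat\rho_T(x+\cdot)$ over $(L_0,2L_0]$ and over $(2L_0,3L_0]$ are therefore both $\rho+\tilde O(x^{-1/5})$, w.o.p.

On the other hand, (5) gives
$$\hat\rho_T(x+z)=\hat\rho_T(x)+z\,\nabla\hat\rho_T(x)+\tilde O(z^2/x).$$
The two averages give two linear equations, whose solution satisfies
$$\delta_x\lesssim x^{-1/5},\qquad\nabla\hat\rho_T(x)\lesssim x^{-3/5}.$$

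Finally, let $z\le m^6$. Up to negligible errors,
$$
\mu_i(z)=Z_i\,E_{x+z}\big[p_{T-s_0}(W_{s_0}-x_i);\ W\text{ avoids the barrier on }[0,s_0]\big].
$$
We may assume $W_{s_0}-x\lesssim1$, and the avoidance event has probability $u(z)+O(e^{-m^6})$. The first expansion now follows from (5). For the second, sum over $i$ and use
$$\hat\rho_{T-s_0}(W_{s_0})=\hat\rho_T(x)+\tilde O(x^{-3/5}).\qquad∎$$

### 5.3. Step 3: Expansion to second order

**Proposition 3.** *For $x\in[n^{1/10},n]$, the following hold w.o.p.*

(a) *For $m<j\le m^5$,*
$$
\mathbb E[\Delta_{x+j}\wedge m\mid\mathcal G_x]=\tau+\tau'\delta_x+\tfrac12\tau''\hat q_x+\tilde O(x^{-3/5}).
$$
*The same formula holds for $\nu$, with $\bar\nu$ in place of $\tau$.*

(b) *The conditional law of $(\Delta_{x+j},\nu_{x+j})_{m<j\le m^5}$ is within $\tilde O(x^{-1/5})$ of the corresponding marginal of $\mathbb Q^\rho$, in total variation.*

*Proof.* Put $\beta_i=\sum_{z\le m^6}\mu_i(z)(e_z-1)$. By conditional independence, the blue configuration $\omega$ in $x+[1,m^6]$ has conditional law $\prod_i(1+\beta_i)$.

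By Lemma 5, $\|\beta_i\|\lesssim x^{-1/2}$ and $\sum_i\|\beta_i\|\lesssim1$. We may thus take logarithms in the Banach algebra. Since $e^{\sum\beta_i}$ is a probability measure,
$$
\prod_i(1+\beta_i)=e^{\sum_i\beta_i}\Big(1-\tfrac12\sum_i\beta_i^2\Big)+\tilde O(x^{-1}).
$$
Lemma 5 also gives
$$\sum_i\beta_i=(\rho+\delta_x)\beta+\tilde O(x^{-3/5}),\qquad\sum_i\beta_i^2=\Big(\sum_iw_i^2\Big)\beta^2+\tilde O(x^{-1}).$$
Expanding $e^{\delta_x\beta}$ to second order, we find
$$
\prod_i(1+\beta_i)=e^{\rho\beta}\big(1+\delta_x\beta+\tfrac12\hat q_x\beta^2\big)+\tilde O(x^{-3/5}). \tag{6}
$$

By Lemma 3, w.o.p. $h_x$ is $a$-good and $T_{x+m^5}-T_x\le m^6$. By (F3), no blue particle outside $\omega$ is involved during that time. So the conditional expectation of a function $f$ of the increments equals $\mathbb E[F_f(\omega)\mid\mathcal G_x]+n^{-\infty}$. Both claims now follow from (6) and Proposition 2. ∎

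### 5.4. Step 4: A law of large numbers with a rate

Divide the sites into blocks of length $m^5$. Consider a block starting after the site $x$. For its first $m$ sites $y$, put $\pi(y)=x-m$. For its other sites, put $\pi(y)=x$.

Let $f_y$ be a linear combination of $1$, $\Delta_y\wedge m$ and $\nu_y\wedge m$. Up to an incomplete block, the partial sums of $f_y-\mathbb E[f_y\mid\mathcal G_{\pi(y)}]$ split into two martingales indexed by the blocks:
$$M^{\rm gap}\ \text{(the first $m$ sites of each block)},\qquad M^{\rm main}\ \text{(the other sites)}.$$
Their increments are $\tilde O(1)$. By Azuma's inequality, their values up to site $x$ are w.o.p. $\tilde O(\sqrt x)$. By Lemma 3, the truncations at $m$ are w.o.p. inactive.

Taking $f_y=\nu_y\wedge m$ and using Proposition 3, we obtain $\sum_{y\le n}\nu_y=n\bar\nu(\rho)+o(n)$. Comparison with (4) gives $\bar\nu(\rho)=\rho$. Configurations satisfying (H) exist for every $\rho$, so $\bar\nu'=1$ and $\bar\nu''=0$.

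From now on we take
$$f_y=g_y:=\Delta_y\wedge m-\tau-\tau'(\nu_y\wedge m-\rho).$$
With this choice the first-order terms in Proposition 3 cancel:
$$
\mathbb E[g_y\mid\mathcal G_{\pi(y)}]=\tfrac12\tau''\hat q_{\pi(y)}+\tilde O(y^{-3/5}). \tag{7}
$$
By (4), w.o.p. and for all $x\le n$,
$$
T_x=x\tau+\tau'\sum_{y=1}^x(\xi(y)-\rho)+\sum_{y=1}^xg_y+\tilde O(x^{1/4}). \tag{8}
$$
Lemma 5 gives $\hat q_x\lesssim x^{-2/5}$, and the first $2n^{1/10}$ sites contribute $\tilde O(n^{1/10})$. Hence, w.o.p.,
$$
T_x-x\tau\lesssim x^{3/5},\qquad n^{1/5}\le x\le n. \tag{9}
$$

### 5.5. Step 5: The quadratic term

**Lemma 6.** *In probability,*
$$\max_{x\le n}\Big|\sum_{2n^{1/5}<y\le x}(\hat q_{\pi(y)}-q_y)\Big|=o(\sqrt n).$$

*Proof.* Let $x\ge n^{1/5}$, and put $k_i=p_{x\tau}(x-x_i)$. Replacing $T_x$ by $x\tau$ in the kernels defining $\hat q_x$ gives
$$
\tilde q_x=\sum_{i\ne j}k_ik_jZ_i(x)Z_j(x)-2\rho\sum_ik_iZ_i(x)+\rho^2 .
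$$
By (5) and (9), each kernel changes by a factor $1+\tilde O(x^{-2/5})$. Since $\delta_x\lesssim x^{-1/5}$, we get w.o.p.
$$\tilde q_x-\hat q_x\lesssim x^{-3/5},\qquad\tilde q_x\lesssim x^{-2/5}.$$

Put $L=\lceil2m\sqrt n\rceil$ and $x'=(x-L)_+$. By the martingale property (1), $\mathbb E[\tilde q_x\mid\mathcal G_{x'}]$ is the same polynomial evaluated at the $Z_i(x')$. If $x'>0$, the particles of $I_x$ start at least $m\sqrt n$ to the right of $x'$, while $T_{x'}\le mn$ w.o.p. So all the $Z_i(x')$ are w.o.p. $1+n^{-\infty}$. If $x'=0$, they equal $1$. In both cases, w.o.p.,
$$\mathbb E[\tilde q_x\mid\mathcal G_{x'}]=q_x+n^{-\infty}.$$

Let $q_x^\circ$ be $\tilde q_x$ truncated at its typical bound $m^Cx^{-2/5}$. We claim that $\mathbb E|\tilde q_x-q^\circ_x|=n^{-\infty}$. Let $\mathcal B$ be the event that $\mathcal A_x$ holds and that (9) holds at $x$. It depends only on the path of the front.

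On $\mathcal B$, Lemma 5 gives $\tilde q_x\lesssim1$, and the truncation is active with probability $n^{-\infty}$. On $\mathcal B^c$, formula (1) bounds $\mathbb E[|\tilde q_x|;\mathcal B^c]$ by a polynomial factor times the largest probability of $\mathcal B^c$ in a system with at most two particles deleted. These systems satisfy (H) uniformly, so that probability is $n^{-\infty}$. This proves the claim.

Now split the sum of the variables $q_x^\circ-\mathbb E[q_x^\circ\mid\mathcal G_{x'}]$ according to the residue of $x$ modulo $L$. Each part is a martingale, and each $x$ occurs at most $m^5$ times as a value of $\pi$. By Doob's inequality, the maximal partial sum has second moment
$$\lesssim L\sum_{x\le n}x^{-4/5}\lesssim n^{7/10}.$$

Finally, (H) gives $\sum_yp_{x\tau}(x-y)\xi(y)-\rho\lesssim x^{-1/4}$. With (5), this yields $q_{\pi(y)}-q_y\lesssim y^{-3/4}$. All the errors therefore sum to $o(\sqrt n)$. ∎

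### 5.6. Conclusion

*Proof of Theorem 2.* Define $v=1/\tau$, and define $\sigma_0>0$ by
$$\tau^3\sigma_0^2=\lim_{N\to\infty}N^{-1}\operatorname{Var}_{\mathbb Q^\rho}\sum_{j\le N}(\Delta_j-\tau'\nu_j).$$
The limit is positive by Proposition 1(c).

By (7), (8) and Lemma 6, the difference $T_x-\Theta_x$ equals the value of $M^{\rm main}+M^{\rm gap}$ at site $x$, up to an error that is $o(\sqrt n)$ in probability, uniformly in $x\le n$. The first $2n^{1/5}$ sites contribute $\tilde O(n^{1/5})$.

The martingale $M^{\rm gap}$ has $O(n/m^5)$ increments, each of size $O(m^2)$. It is therefore $o(\sqrt n)$.

The increments of $M^{\rm main}$ are $O(m^6)=o(\sqrt n)$. By Propositions 3(b) and 1(b), their conditional variances beyond the site $n^{1/10}$ are w.o.p. $m^5\tau^3\sigma_0^2(1+o(1))$. The martingale central limit theorem [5, Theorem 7.1.4] gives the claimed convergence on $[0,1]$, and hence on every compact interval.

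By (9) and the Borel–Cantelli lemma, $T_n/n\to\tau$ almost surely. Moreover, Lemma 3 shows that w.o.p.
$$\sup_{t\le T_{2n}}(R_t-r_t)\le a^2. \tag{10}$$
Hence $r_t/t\to v$ almost surely. ∎

*Proof of Theorem 1.* Rosenthal's inequality and the Borel–Cantelli lemma show that $\xi$ almost surely satisfies (H). Theorem 2 therefore applies conditionally on $\xi$.

By independence,
$$
\mathbb Eq_x=(\chi-\rho)\,p_{2x\tau}(0)\sim\frac{\chi-\rho}{\sqrt{4\pi D_B\tau x}},\qquad \mathbb Eq_x^2\le\frac Cx ,
$$
where the first relation is read as $\mathbb Eq_x=0$ if $\chi=\rho$.

Cutting the kernels at distance $n^{3/5}$ changes $q_x$, for $x\le n$, by $n^{-\infty}$ in $L^2$. The resulting variables are $2n^{3/5}$-dependent. Splitting into residue classes as in Lemma 6, we get
$$\max_{x\le n}\Big|\sum_{y\le x}(q_y-\mathbb Eq_y)\Big|=o(\sqrt n)\quad\text{in probability}.$$

Donsker's theorem applies to the linear term of $\Theta$. The conditional limit in Theorem 2 does not depend on $\xi$, so the two Brownian motions are independent. Therefore
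$$
\frac{T_{\lfloor nu\rfloor}-nu\tau}{\sqrt n}\ \Longrightarrow\ Y_u:=\big(\tau^3\sigma_0^2+\chi(\tau')^2\big)^{1/2}B_u+\frac{\tau''(\chi-\rho)}2\sqrt{\frac u{\pi D_B\tau}} .
$$
The limit is continuous. Passing to inverse functions [16] gives $n^{-1/2}(R_{nt}-vnt)\Rightarrow-vY_{vt}$. By (10), the same holds for $r_{nt}$. Since $v^3(\tau')^2=(v')^2/v$, this is the stated limit. ∎

## 6. The case $D_B=0$ and the sign of the correction

*Proof of Theorem 3(a).* Take Poisson data with $\rho\le1$, and put $\theta=\sqrt\rho$. Let $V_t=\sum e^{\theta Y_t}$, where the sum runs over the positions of the red particles.

Given the red history, the blue intensity is at most $\rho$ at every site. So the motion of the red particles increases $V$ at mean rate at most $\theta^2V$, and infections increase it at mean rate at most $2\rho V$. Hence
$$\mathbb P(T_n\le t)\le\mathbb E[V_0]\,e^{3\rho t-\theta n},$$
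and $\tau(\rho)\ge1/(3\sqrt\rho)$. A function with this lower bound cannot be concave on any interval $(0,\rho_0)$. ∎

*Proof of Theorem 3(b).* Let $\Lambda$ be the law of an i.i.d. Poisson($\rho$) configuration on $(-\infty,0]$. Let $\Lambda^+$ be the same law with one particle added at $0$.

Consider red walks confined to $(-\infty,0]$ by suppressing their jumps from $0$ to $1$. The law $\Lambda$ is stationary for this system. The suppressed jumps form a stationary point process of intensity $\rho D_R/2$. By the Mecke formula, the configuration at a typical point of this process has law $\Lambda^+$.

The Palm measure of a stationary point process is invariant under the shift to the next point, and its mean spacing is the inverse of the intensity [1, Chapter 1]. So, starting from $\Lambda^+$, the next suppressed jump occurs after mean time $2/(\rho D_R)$. At that moment, the particles other than the jumping one have law $\Lambda$.

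The frog model agrees with the confined system until this moment, which is $T_1$. Site $1$ then holds the jumping particle and an independent Poisson number of newly infected ones. Seen from site $1$, the red configuration again has law $\Lambda^+$. Hence $(\Delta_x)$ is stationary with mean $2/(\rho D_R)$.

The initial history is $a$-good with probability $1-e^{-ca}$. By Proposition 1(a), the stationary sequence $(\Delta_x)$ has the law given by $\mathbb Q^\rho$. In particular, $\tau(\rho)=2/(\rho D_R)$. The ergodic theorem and Proposition 1(b) give $T_n/n\to\tau$ almost surely. ∎

*Proof of Theorem 3(c).* Proposition 2 is uniform in $D_B\in[0,1]$. Fix $m$ and take $h=h^0$, so that $u\equiv1$ and $\beta$ does not depend on $D_B$.

For each $\omega$, the value $F_f(\omega)$ is continuous at $D_B=0$, because with probability tending to one no blue particle of $\omega$ jumps before time $m^6$. By dominated convergence, $\langle\beta^le^{\rho\beta},F_f\rangle$ converges as $D_B\to0$, uniformly in $\rho\in J$.

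Letting $m\to\infty$, we conclude that $\tau\to2/(\rho D_R)$ in $C^2(J)$. Thus $v\to\rho D_R/2$ in $C^2(J)$ and $v^2\tau''\to D_R/\rho$, which gives the asymptotics of $\kappa$. ∎
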